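# Torelli groups and IA-automorphism groups are finitely presented

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Torelli group $\mathcal I_g$ is finitely presented for $g\ge4$, and that $\mathrm{IA}_n$ is finitely presented for $n\ge4$. More generally, both are of type $F_k$ in a stable range. We deduce the conjectured description of the whole stable rational cohomology ring of $\mathrm{IA}_n$.

## 1. Introduction

Let $\mathrm{IA}_n$, $\mathrm{IO}_n$ and $\mathcal I_g$ be the kernels of the actions on first homology of $\mathrm{Aut}(F_n)$, $\mathrm{Out}(F_n)$ and the mapping class group of a closed oriented surface of genus $g$. A space has *type $F_k$* if it is homotopy equivalent to a CW complex with finite $k$-skeleton. A group has type $F_k$ if its classifying space does. Thus type $F_2$ means finitely presented.

### Previous results

Magnus proved in 1935 that $\mathrm{IA}_n$ is finitely generated, and Johnson proved in 1983 that $\mathcal I_g$ is finitely generated for $g\ge3$. The group $\mathrm{IA}_2$ is free of rank two, and $\mathrm{IA}_3$ is not finitely presented [KM]. Finite presentability has remained open for all $n\ge4$ and all $g\ge3$; see [E, G2] and Problem 2.9 of Kirby's list. The strongest partial results I know are the following.

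* Following work of Minahan and Putman on $H_2$ [MP], Gaifullin proved that $H_k(\mathcal I_g;\mathbb Z)$ is finitely generated for $k\le g-2$ [G1], and for $(k,g)=(2,3)$ [G2].
* Day and Putman proved that $H_2(\mathrm{IA}_n;\mathbb Z)$ is finitely generated as a $\mathrm{GL}_n(\mathbb Z)$-module [DP]. Ershov proved that certain partial Torelli groups, which contain $\mathrm{IA}_n$ with infinite index, are finitely presented [E].
* Katada conjectured [K1], and then proved ([K2] and the appendix to [Li]), that the subring $H_A^*(\mathrm{IA}_n;\mathbb Q)$ generated by $H^1$ is stably dual to an explicit representation $W_*$. Habiro–Katada [HK] and Lindell [Li] computed the stable cohomology under unproved finiteness and algebraicity hypotheses.

### New results

**Theorem A.** For $g\ge4$, the group $\mathcal I_g$ is finitely presented, and is of type $F_{g-2}$. The same holds for a surface with one puncture or one boundary component.

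**Theorem B.** The groups $\mathrm{IA}_n$ and $\mathrm{IO}_n$ are finitely presented for $n\ge4$. Hence $\mathrm{IA}_n$ is finitely presented if and only if $n\ne3$. Both groups are of type $F_k$ for $n\ge2(k+1)!$.

**Theorem C.** For $n\gg k$, $H^k(\mathrm{IA}_n;\mathbb Q)$ is a finite-dimensional algebraic representation of $\mathrm{GL}_n(\mathbb Z)$. In a range of degrees tending to infinity with $n$, there is an equivariant ring isomorphism
$$H^*(\mathrm{IA}_n;\mathbb Q)\cong H_A^*(\mathrm{IA}_n;\mathbb Q)\otimes\mathbb Q[y_4,y_8,\dots],$$
where $y_{4i}$ is invariant of degree $4i$ and $H_A^*(\mathrm{IA}_n;\mathbb Q)\cong W_*^\vee$.

Theorem C proves the conjecture of Habiro and Katada. It also proves the stability conjecture of Church and Farb in the form stated in [HK]. I do not expect the factorial bound in Theorem B to be optimal. Finite presentability of $\mathcal I_3$ remains open.

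### Method

From Gaifullin [G1] we take the idea of controlling one transvection at a time, using homologous curves, and then applying bounded generation. We apply it to relations instead of homology classes. The arithmetic group does not act on relations, because each identity in it holds only modulo finitely many relators. Section 2 controls these errors using the centrality of $K_2$ over an infinite product of copies of $\mathbb Z$. Section 3 turns the result into a geometric criterion. Sections 4–6 verify the criterion.

## 2. An algebraic criterion

In Sections 2 and 3, $Q$ is $\mathrm{SL}_n(\mathbb Z)$ with $n\ge4$, or $\mathrm{Sp}_{2g}(\mathbb Z)$ with $g\ge3$. We are given an extension
$$1\to N\to G\to Q\to1$$
with $G$ of type $F_\infty$ and $N$ of type $F_k$, where $k\ge1$. The group $Q$ is of type $F_\infty$. Write $x_\alpha(a)$ for its root elements. We use two theorems.

* **Bounded generation** [CK, T]. There are roots $\alpha_1,\dots,\alpha_l$ such that every element of $Q$ has the form $x_{\alpha_1}(a_1)\cdots x_{\alpha_l}(a_l)$.
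* **Centrality of $K_2$** [vdK, La]. For these root systems and every commutative ring $R$, the kernel of the map from the Steinberg group $\mathrm{St}(R)$ to $\mathrm{SL}_n(R)$ or $\mathrm{Sp}_{2g}(R)$ is central.

Choose a model of $BN$ with one vertex and finite $k$-skeleton $L$. Put
$$\Pi=\pi_1L,\qquad M=\ker(\pi_kL\to\pi_kBN).$$
A *submodule* of $M$ is a $\Pi$-invariant subgroup. For $k=1$, $M$ is the nonabelian group of relations, and submodules are normal subgroups of $\Pi$. In all cases we write $+$ for the join of submodules.

A submodule is *bounded* if it lies in a finitely generated submodule. Equivalently, it dies in some finite subcomplex of $BN$ containing $L$. **If $M$ is bounded, then $N$ has type $F_{k+1}$.**

A *lift* of $q\in Q$ is a based cellular map $\phi:L\to L$ that induces on $N$ conjugation by some preimage of $q$. Lifts exist, and satisfy $\phi(x\cdot m)=\phi(x)\cdot\phi(m)$ for $x\in\Pi$ and $m\in M$. The action of any $x\in\Pi$ is realized by a lift of $1$. Let $\phi B$ be the submodule generated by the image of $B$. It is bounded if $B$ is.

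For two lifts of the same element, write $\phi\sim_B\psi$ if there is $x\in\Pi$ with
$$\phi(m)\equiv x\cdot\psi(m)\pmod B\qquad\text{for all }m\in M.$$
This is an equivalence relation. It implies
$$\phi\theta\sim_B\psi\theta,\qquad\theta\phi\sim_{\theta B}\theta\psi,\qquad\phi C\subset\psi C+B.$$
Any two lifts of the same element satisfy $\phi\sim_B\psi$ for some bounded $B$. Indeed, after correction by some $x$ they are based homotopic in $BN$, and the homotopy lies in a finite subcomplex.

Fix a lift $\phi_q$ of each $q\in Q$. For a word $w$, let $\phi_w$ be the composite of the lifts of its letters. Put $S=\{x_\alpha(\pm1)\}$.

**Lemma 2.1.** There is a bounded $B$ such that $M$ is the only submodule that contains $B$ and is invariant under all $\phi_s$, $s\in S$.

*Proof.* Exhaust $M$ by bounded submodules $B_1\subset B_2\subset\cdots$. Let $B_j'$ be the smallest submodule containing $B_j$ and invariant under the $\phi_s$. Put $M_j=M/B_j'$, so that $\varinjlim M_j=0$.

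Take a finite monoid presentation of $G$ whose generators are generators of $\Pi$, their inverses, and the chosen preimages of the elements of $S$. Each relation gives two self-maps of $L$ that are based homotopic in $BN$. So for large $j$, the group $G$ acts on $\pi_kL/B_j'$, compatibly with the action of $\Pi$. When $k=1$, this shows that $M_j$ is central in $\Pi/B_j'$. In all cases $M_j$ is an abelian $G$-module.

The attaching maps of the $(k+1)$-cells of $BN$ define a cocycle whose values generate $M_j$. Its class $c_j\in H^{k+1}(N;M_j)$ is $Q$-invariant, by naturality under the $\phi_s$. The finiteness hypotheses give
$$\varinjlim H^{k+1}(G;M_j)=0,\qquad\varinjlim H^p(Q;H^q(N;M_j))=0\quad(q\le k).$$
The Hochschild–Serre spectral sequence now gives $\varinjlim H^{k+1}(N;M_j)^Q=0$. Hence $c_j=0$ for some $j$. Then $M_j$ is generated by the values of a $k$-cochain on the finitely many $k$-cells. It therefore dies in some $M_{j'}$, which means that $M_{j'}=0$. ∎

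Say that a finitely generated subgroup $P\le Q$ *acts locally finitely* if every bounded submodule lies in a bounded submodule invariant under the lifts of a fixed finite symmetric generating set of $P$. Different lifts agree modulo a bounded submodule. So the property is independent of all choices, and it passes to finitely generated subgroups.

**Lemma 2.2.** If $P$ and $\langle u\rangle$ act locally finitely and $u$ normalizes $P$, then $\langle P,u\rangle$ acts locally finitely.

*Proof.* Enlarge a given bounded submodule to a bounded $P$-invariant $B_0$ with the following property. For each generator $s$ of $P$ and each sign, $\phi_s\phi_{u^{\pm1}}\sim_{B_0}\phi_{u^{\pm1}}\phi_w$ for some word $w$ in the generators of $P$. Put
$$B_{j+1}=B_j+\phi_uB_j+\phi_{u^{-1}}B_j.$$
By induction each $B_j$ is $P$-invariant. Their union is invariant under $\phi_{u^{\pm1}}$, and it is bounded by the hypothesis on $u$. ∎

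**Proposition 2.3.** If every root subgroup acts locally finitely, then $M$ is bounded.

*Proof.* **Step 1: an action of a Steinberg group.** Put $I=S\times Q$. Consider the families of lifts $(\psi_i)_{i\in I}$ such that $\sum_i\psi_iB$ is bounded for every bounded $B$. They form a monoid. Identify $(\psi_i)$ with $(\psi_i')$ if there is a single bounded $B$ with $\psi_i\sim_B\psi_i'$ for all $i$. This is a congruence. Let $\mathcal O$ be the quotient monoid.

Regard $x_\alpha(a)$ as a word of length $|a|$ in $S$. We claim that
$$x_\alpha\big((a_i)_i\big)\longmapsto(\phi_{x_\alpha(a_i)})_i$$
defines a homomorphism $\mathrm{St}(\mathbb Z^I)\to\mathcal O^\times$.

These families lie in the monoid by hypothesis. In every coordinate, a given Steinberg relation takes place in the nilpotent group $P$ generated by the root subgroups for the roots $b\alpha+c\beta$ with $b,c\ge0$. Here $\alpha\ne-\beta$ are fixed. By repeated use of Lemma 2.2, $P$ acts locally finitely.

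Choose a bounded $P$-invariant $B$ such that the relations of a finite monoid presentation of $P$ hold up to $\sim_B$. Then $\phi_w\sim_B\phi_{w'}$ for *all* words $w,w'$ that are equal in $P$. This proves the claim.

**Step 2: uniform identities.** For each $q\in Q$, choose a word $w_q=x_{\alpha_1}(a_1)\cdots x_{\alpha_l}(a_l)$ representing $q$, with $w_1$ empty. For $i=(s,q)\in I$, put
$$\kappa_i=\phi_{s\,w_q\,w_{sq}^{-1}}.$$
The family of words $(s\,w_q\,w_{sq}^{-1})_i$ defines one element of $\mathrm{St}(\mathbb Z^I)$. Its matrix is the identity, so it is central. By Step 1 there is a single bounded $B$ such that, for all $i=(s,q)$ and $t\in S$,
$$\phi_s\phi_{w_q}\sim_B\kappa_i\phi_{w_{sq}},\tag{1}$$
$$\phi_t\kappa_i\sim_B\kappa_i\phi_t.\tag{2}$$
Enlarge $B$ so that it also satisfies Lemma 2.1.

**Step 3: compactness.** The submodule $C=\sum_q\phi_{w_q}B$ is bounded and contains $B$. For $T\subset I$, let $C_T$ be the smallest submodule containing $C$ and invariant under $\kappa_i$ for all $i\in T$. We claim:
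$$\text{if }\phi_sC\subset C_T\text{ for all }s\in S,\text{ then }C_T=M.\tag{3}$$
Indeed, $\{m\in C_T:\phi_s(m)\in C_T\}$ is a submodule containing $C$. By (2), it is invariant under $\kappa_i$ for $i\in T$. So it equals $C_T$, and Lemma 2.1 applies.

By (1) and (3), $C_I=M$. Now $C_I$ is the directed union of the $C_T$ with $T$ finite, and $\sum_s\phi_sC$ lies in a finitely generated submodule. So the hypothesis of (3) holds for some finite $T$, and $M=C_T$.

Finally, each $\kappa_i$ lifts $1$, so $\kappa_i\sim_{B_i}\mathrm{id}$ for some bounded $B_i$. The bounded submodule $C+\sum_{i\in T}B_i$ is invariant under $\kappa_i$ for $i\in T$. It therefore contains $C_T=M$. ∎

## 3. Tame groups

Let $\delta:\Gamma\to A$ be a surjection onto a finitely generated free abelian group. For a space $Z$ mapping to $B\Gamma$, let $\hat Z$ be the induced $A$-cover. Call $\Gamma$ **$k$-tame** over $A$ if every map from a finite complex to $B\Gamma$ factors, up to homotopy, through some $Z\to B\Gamma$ with $\hat Z$ of type $F_k$.

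Three properties follow directly from the definition.

* **(T1)** A product of $k$-tame groups is $k$-tame over the product of the abelian groups.
* **(T2)** If $\Gamma$ is $k$-tame and $A'\le A$, then $\delta^{-1}(A')$ is $k$-tame over $A'$. To see this, replace $Z$ by $\hat Z/A'$.
* **(T3)** Any group $\Gamma_1\times\mathbb Z$ is $k$-tame over its second factor, for all $k$. Here take $Z=K\times S^1$ with $K$ finite.

**Lemma 3.1.** Let $A=\mathbb Z$. Suppose $\Gamma$ acts without rotations on a $(k-1)$-connected simplicial complex. Suppose that, for $p\le k$, the stabilizer of each $p$-simplex maps onto $\mathbb Z$ and is $(k-p)$-tame. Then $\Gamma$ is $k$-tame.

*Proof.* We first show that, over $\mathbb Z$, the space $Z$ in the definition may be taken finite. After enlarging the given finite complex $K$, we may assume that $\hat Z$ is connected. Model $Z$ as the mapping torus of a based cellular self-equivalence $\phi$ of a one-vertex complex with finite $k$-skeleton $J$. Let $\psi$ be a based cellular homotopy inverse.

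Take a finite connected subcomplex $Z'\subset Z$ containing the image of $K$, the mapping torus of $\phi|_J$, and a based homotopy from $\phi\psi|_J$ to the inclusion. The $k$-skeleton of $\hat Z'$ lies in a telescope of copies $J_i$ of $J$. Compact subsets of the telescope can be pushed forward into a single $J_i$. Within $\hat Z'$, each $J_{i+1}$ can be pushed back into $J_i$ using $\psi$.

Hence $\pi_jJ_0\to\pi_j\hat Z'$ is onto for $j\le k$. It is injective for $j<k$, because $\pi_jJ_0\to\pi_j\hat Z$ is. So $\hat Z'$ has type $F_k$.

Now build the Borel construction on the $k$-skeleton of the given complex by attaching spaces $B\Gamma_\sigma\times D^p$. We claim that each attachment preserves the following property: maps from finite complexes factor through finite complexes whose covers have type $F_k$.

A compact subset of $Z_1\cup(B\Gamma_\sigma\times D^p)$ lies in some finite complex $K_1\cup(K_0\times D^p)$. Using a mapping cylinder, extend $K_0\to B\Gamma_\sigma$ to a finite complex $K_0'$ whose cover has type $F_{k-p}$. Then extend $K_1\cup(K_0'\times S^{p-1})\to Z_1$ to a finite complex $K_1'$ whose cover has type $F_k$. The cover of $K_1'\cup(K_0'\times D^p)$ has type $F_k$, which proves the claim.

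Finally, $B\Gamma$ is obtained from this Borel construction by attaching cells of dimension greater than $k$. This also preserves the property. ∎

A *transvection* will mean a conjugate of $x_\alpha(1)$, with $\alpha$ long in the symplectic case. Write $G_P$ for the preimage in $G$ of $P\le Q$.

**Theorem 3.2.** Suppose that, for each transvection $t$, some finite-index subgroup of $G_{\langle t\rangle}$ maps onto $\langle t\rangle$ and is $(k+1)$-tame over it. Then $N$ has type $F_{k+1}$.

*Proof.* Let $\Gamma$ be such a subgroup, and let $\gamma\in\Gamma$ map to $t$. Realize conjugation by $\gamma$ by a based cellular self-map of $BN$, with restriction $\phi$ to $L$. The mapping torus of this self-map is $BG_{\langle t\rangle}$.

Let $B$ be bounded, so that it dies in a finite complex $L'\supset L$. Let $K$ be the union of $L'$ and the mapping torus of $\phi$. In $\hat K$, every element $\phi^a(b)$ with $a\ge0$ and $b\in B$ dies.

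Let $K_0$ and $L_0$ be the finite covers determined by $\Gamma$. Factor $K_0\to B\Gamma$ through a space $Z$ with $\hat Z$ of type $F_{k+1}$. We obtain maps
$$L_0\to\hat K_0\to\hat Z\to BN$$
whose composite is homotopic to the natural map. Choose a model of $\hat Z$ with finite $(k+1)$-skeleton, and make the maps cellular. All the elements $\phi^a(b)$ die in that skeleton, and hence in one finite subcomplex of $BN$. Thus $\sum_{a\ge0}\phi^aB$ is bounded.

The same argument applies to a lift $\psi$ of $t^{-1}$. If $B$ is large enough that $\phi\psi\sim_B\mathrm{id}\sim_B\psi\phi$, then $\sum_{a\ge0}(\phi^aB+\psi^aB)$ is invariant under both lifts. So $\langle t\rangle$ acts locally finitely.

A short root element of $\mathrm{Sp}_{2g}(\mathbb Z)$ is a product $t_{u+v}t_u^{-1}t_v^{-1}$ involving three commuting transvections. By Lemma 2.2, all root subgroups act locally finitely. Now apply Proposition 2.3. ∎

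## 4. Homologous curves and spheres

We treat two cases together. A connected manifold of *genus $g$* is either a compact oriented surface of genus $g$, or $\#_g(S^1\times S^2)$ with some open balls removed. A *wall* is an isotopy class of essential nonperipheral simple closed curves, respectively embedded spheres. A *system* is a set of disjoint walls. Its *pieces* are the components obtained by cutting along it.

We freely use the following standard facts; see [Lau, Hat] for spheres. Pairwise disjoint walls can be realized disjointly, uniquely up to isotopy. The other walls disjoint from a system are the walls of its pieces. Homotopic essential spheres are isotopic.

Write $e(Z)\ge E$ to mean that $Z$ is $(E-2)$-connected. Thus $e(\emptyset)=0$, and $e(Z*Z')\ge e(Z)+e(Z')$. Define
$$\epsilon(h)=h\ \text{ for curves},\qquad\epsilon(h)=\max\{\min(h,3),\lceil h/3\rceil\}\ \text{ for spheres}.$$
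In both cases $\epsilon$ is subadditive and $\epsilon(h)\le h$.

**Theorem 4.1.** Let $X$ be closed of genus $n\ge2$, and let $f\in H^1(X;\mathbb Z)$ be primitive. Let $\mathcal C_f$ be the complex of systems of walls each dual to $\pm f$. Then $e(\mathcal C_f)\ge\epsilon(n-1)$. In particular, $\mathcal C_f$ is simply connected for $n\ge4$.

For curves, Minahan proved the homological version, that $\mathcal C_f$ is $(n-3)$-acyclic [Mi]. We need the homotopical version. The idea of lowering the weight of a cycle comes from [HM, Mi].

### 4.1. Tools

Attaching a cone on a space with $e\ge E$ amounts, up to homotopy, to attaching cells of dimension at least $E$. If $Z'$ is obtained from $Z$ by such attachments, then
$$e(Z)\ge\min(E,e(Z')),\qquad e(Z')\ge\min(E+1,e(Z)).\tag{4}$$

We use three known results.

* **(C1)** The complex $\mathcal N(X)$ of systems with connected complement in a manifold of genus $g$ has $e\ge g$ [Har; HW1, Proposition 3.2]. It is therefore weakly Cohen–Macaulay of dimension $g-1$.
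* **(C2)** Fix points on two distinct boundary circles of a surface of genus $g$. The complex of systems of arcs between these points with connected complement has $e\ge2g+1$ [Har].
* **(C3)** Let $K$ be weakly Cohen–Macaulay of dimension $d$. Give each vertex $v$ of each simplex $\sigma$ a nonempty set of allowed labels, which can only shrink as $\sigma$ grows. The complex of labelled simplices is $\lfloor(d-2)/2\rfloor$-connected [HW2, Theorem 3.6].

The next lemma is a variant of the nerve lemma of [KL].

**Lemma 4.2.** Let $W$ be a simplicial complex and $P$ a finite-dimensional poset. Assign to each simplex $w$ an upward closed subset $P_w\subset P$, which shrinks as $w$ grows. Put $W_c=\{w:c\in P_w\}$. Suppose that, for all $w$ and $c$,
$$e(W)\ge E,\qquad e(P_w)\ge E-\dim w,\qquad e(W_c)+e(P_{>c})\ge E-1.$$
Then $e(P)\ge E$. For a vertex $w$, it suffices that $P_w$ lie in a subposet $P_w'$ with $e(P_w')\ge E$.

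*Proof.* Put $H=\bigcup_w|w|\times|P_w|$. Define $H'\supset H$ in the same way, using $P_w'$ at the vertices. By Quillen's fibre lemma, $H\to|P|$ attaches cells of dimension at least $\min_c\big(e(W_c)+e(P_{>c})\big)$, up to homotopy. So every sphere of dimension at most $E-2$ in $|P|$ lifts to $H$ up to homotopy. Similarly, $H'\to|W|$ attaches cells of dimension at least $E$, so $e(H')\ge E$. The map $H\to|P|$ factors through $H'$. ∎

### 4.2. Separating walls

A *cobordism* is a possibly disconnected manifold whose boundary components are divided into *inputs* and *outputs*, with at least one of each in every component.

Consider a connected cobordism of genus $g$ with $a$ inputs and $b$ outputs, other than a cylinder. Let $Y(g;a,b)$ be the poset of walls that separate all inputs from all outputs. The side containing the inputs is the *inside*, and the order is inclusion of insides. Below, $[\,\cdot\,]$ is $1$ if the condition holds and $0$ otherwise.

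**Lemma 4.3.** We have $e(Y(g;a,b))\ge\epsilon(d)$, where $d=g-1+[a\ge2]+[b\ge2]$.

*Proof.* The case $g=0$ is clear. Induct on $g$. For fixed $g$, treat $\min(a,b)=1$ first and then induct on $a$. We apply Lemma 4.2 to $P=Y(g;a,b)$, letting $P_w$ consist of the walls having $w$ inside. Write $p=\dim w$, and let $h$ be the genus inside $c$. Then $P_{>c}=Y(g-h;1,b)$.

**The case $a=1$.** Take $W=\mathcal N(X)$. Then $P_w=Y(g-p-1;2p+3,b)$ has $e\ge\epsilon(d-p)$. Also $h\ge1$, and $e(W_c)+e(P_{>c})\ge h+\epsilon(d-h)$. Lemma 4.2 applies. The case $b=1$ is symmetric.

**The case $a,b\ge2$, for curves.** Take the complex (C2) for two of the inputs. Cutting along $w$ leaves a surface of genus $g'\ge g-p$ with $a'$ inputs, and $a'<a$ if $g'=g$. If $a'=1$, then $P_w$ has a least element. Otherwise $P_w=Y(g';a',b)$ has $e\ge g+1-p$. Finally, $e(W_c)+e(P_{>c})\ge2h+1+g-h$. Hence $e(P)\ge g+1$.

**The case $a,b\ge2$, for spheres.** We prove the two bounds in $\epsilon$ separately.

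First put $E=\lceil(g+1)/3\rceil$. Label each sphere in a simplex of $\mathcal N(X)$ by a homotopy class of paths from the first input to the second, crossing that sphere once and missing the others. By (C3), the labelled complex $W$ has $e(W)\ge\lceil g/2\rceil\ge E$. Likewise $e(W_c)\ge\lceil h/2\rceil$, so $e(W_c)+e(P_{>c})\ge E-1$.

Cutting along the spheres and drilling out the paths identifies $P_w$ with $Y(g-p-1;a,b)$. This has $e\ge E-p$ when $p\ge1$. For a vertex $w$, let $P_w'$ consist of the walls that miss its path. This poset has a least element if $a=2$, and is $Y(g;a-1,b)$ otherwise. Lemma 4.2 gives $e(P)\ge E$.

It remains to show that $P$ is connected for $g\ge1$ and simply connected for $g\ge2$. Let $F$ be the fundamental group. Keep one input and one output fixed, and push the other boundary spheres along loops. This gives an action of $F^{a-1}\times F^{b-1}$ on $P$.

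Minimal elements of $P$ correspond to tuples of homotopy classes of paths from the fixed input to the other inputs. Maximal elements correspond to such tuples for the outputs. Every minimal element $c_-$ lies below every maximal element $c_+$, and the group acts transitively on these pairs. Capping the moving boundary spheres is an invariant operation, and it is injective on the interval $[c_-,c_+]$. So this contractible interval is a strict fundamental domain.

The stabilizers of $c_+$ and $c_-$ are the two factors $F^{a-1}$ and $F^{b-1}$. They generate the group, so $P$ is connected. By [BH, II.12], $P$ is simply connected if the group is the colimit of the stabilizers over the fundamental domain.

The stabilizer of an intermediate wall is $A^{a-1}\times B^{b-1}$, where $A$ and $B$ are the fundamental groups of its two sides. Hence the colimit is generated by the two factors. Every nontrivial free splitting $F=A*B$ occurs in this way. Let $u_1,\dots,u_g$ be a basis of $F$, with $g\ge2$. The free complements of $\langle u_i\rangle$ generate $F$, since among their elements are $u_j$ and $u_ju_i$ for $j\ne i$. So the two factors commute in the colimit, as required. ∎

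### 4.3. Cuts of small weight

For a cobordism $X$, put $\rho(X)=\sum(g+a-1)$, summed over its components. This is additive under composition of cobordisms.

A *marking* declares each input *active* or *inactive*, subject to one rule: a component with only one input must be a cylinder if that input is inactive.

For a connected marked cobordism other than a cylinder, define a complex $\mathcal E(X)$ as follows. A vertex is a separating wall that has all outputs on one side, and has at least two inputs or an active input on the other side. We call this other side its inside. Simplices are systems of such walls. If there is only one output, add a parallel copy of it as a cone vertex. For a cylinder put $\mathcal E=\emptyset$. For disconnected $X$, take the join over the components.

**Lemma 4.4.** We have $e(\mathcal E(X))\ge\epsilon(\rho(X))$.

*Proof.* We may assume that $X$ is connected and has at least two outputs. Induct on $\rho=\rho(X)$. If there is one input, or there are exactly two inputs and both are inactive, this is Lemma 4.3.

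Otherwise choose an input $p$, inactive if possible. Capping $p$ gives a marked cobordism $X'$. Call a vertex *old* if it becomes a vertex of $\mathcal E(X')$, and *new* otherwise. The complex spanned by the old vertices maps to $\mathcal E(X')$ by a homotopy equivalence. This is the usual argument for forgetting a puncture (cf. [KLS]): the fibre over an interior point of a simplex is its dual tree in the universal cover, which records the position of $p$.

There are three possible kinds of new vertex $c$. Write $h$ for the genus inside $c$.

| Inputs inside $c$ | Complex of vertices inside $c$ | Complex of old vertices outside $c$ |
|---|---|---|
| $p$ and an active input, with $h=0$ | empty | $\mathcal E$ of the outside, with $c$ active |
| $p$ and another input, both inactive | $Y(h;2,1)$ | $\mathcal E$ of the outside, with $c$ inactive |
| $p$ alone, all inputs being active | $Y(h;1,1)$ | $\mathcal E$ of the outside, with $c$ inactive |

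Disjoint new vertices are nested. Add them to the old complex from the inside outwards. Begin with one that encloses $p$ and one other input and has $h=0$. Its link maps isomorphically to $\mathcal E(X')$, so adding it makes the complex contractible.

The link of each later vertex is the join of the two complexes in its row. In the three rows, the outside has $\rho$-value $\rho-1$, $\rho-h-1$ and $\rho-h$, respectively. By induction and Lemma 4.3, each link has $e\ge\epsilon(\rho-1)\ge\epsilon(\rho)-1$. Apply (4). ∎

A *cut* of a marked cobordism $X$ is an isotopy class of decompositions of $X$ as a composite of cobordisms $\Omega$ and $X-\Omega$. Here $\Omega$ contains the inputs and must obey the marking rule. The *weight* of the cut is the number of outputs of $\Omega$. We mark $X-\Omega$ by declaring an input inactive exactly when it is joined to an inactive input of $X$ by a cylinder component of $\Omega$. This obeys the marking rule.

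Let $P(X,s)$ be the poset, under inclusion, of cuts of weight at most $s$, omitting the collar of the inputs. Then
$$P(X,s)_{>\Omega}=P(X-\Omega,s).$$

**Lemma 4.5.** Let $X$ have $a$ inputs. Suppose that $s\ge a$, or that $s=a-1$ and all inputs are inactive. Then $e(P(X,s))\ge\epsilon(\rho(X))$.

*Proof.* Induct on the sum of $2g+a+b-2$ over the components, and apply Lemma 4.2 with $W=\mathcal E(X)$. For a simplex $w$, the insides of its vertices, together with the collar of the inputs, form a cut $\Omega_w\in P(X,s)$. Let $P_w$ consist of the cuts containing $\Omega_w$. It is contractible. Moreover $W_\Omega=\mathcal E(\Omega)$, and $X-\Omega$ has at most $s$ inputs. Therefore
$$e(W_\Omega)+e(P_{>\Omega})\ge\epsilon(\rho(\Omega))+\epsilon(\rho(X-\Omega))\ge\epsilon(\rho(X)).\qquad∎$$

Now let $X$ be connected of genus $g$, with $r\ge2$ inputs and $r$ outputs. For a set $U$ of pieces of a system $\tau$, put
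$$\mathrm{wt}(U)=\#\{\text{walls between }U\text{ and its complement}\}+\#\{\text{inputs not in }U\}+\#\{\text{outputs in }U\}.$$
Let $D(X)$ be the poset of systems that admit a set $U$ with $\mathrm{wt}(U)<r$.

**Lemma 4.6.** We have $e(D(X))\ge\epsilon(g+r-1)$.

*Proof.* Make all inputs inactive. Send a chain in $P(X,r-1)$ to the system of walls occurring in its cuts. By Lemma 4.5 and Quillen's fibre lemma, it suffices to show that, for each $\tau\in D(X)$, the cuts in $P(X,r-1)$ supported on $\tau$ form a contractible poset.

Let $U_0$ minimize the weight. Weight is submodular, so $\mathrm{wt}(U\cap U_0)\le\mathrm{wt}(U)$. Hence $U\supset U\cap U_0\subset U_0$ contracts the poset $\{U:\mathrm{wt}(U)<r\}$.

View $U$ as a submanifold, adding a collar of the inputs and removing a collar of the outputs. First delete its components with at most one input, keeping the input collars. Then add all complementary components that have no output. These two operations preserve order and do not increase weight. They deformation retract this poset onto the poset of cuts in question. ∎

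### 4.4. Proof of Theorem 4.1

For a system $\sigma$, let $Z(\sigma)$ be the affine space of real combinations of its cooriented walls that represent $f$. If it is nonempty, it is a coset of the coboundaries of the dual graph. Let $\mathcal S$ be the poset of systems with $Z(\sigma)\ne\emptyset$.

**Step 1: $\mathcal S$ is contractible.** For spheres, $\mathcal S$ contains the contractible poset of systems with simply connected pieces. Those containing a given $\sigma$ form a product of such posets, one for each piece, and each factor is contractible [Hat]. Quillen's fibre lemma applies.

For curves, use the contractible complex of cycles of [BBM], and map each cell to its support. The cells supported in $\sigma$ are the bounded faces of the essential arrangement of coordinate hyperplanes in $Z(\sigma)$. They form a contractible complex [BLSWZ, §4.5], so Quillen's lemma applies again.

**Step 2: levels and cores.** Define the *level* of $\sigma$ to be the minimum of the $\ell^1$-norm on $Z(\sigma)$. It is a positive integer, because it is attained at a point vanishing on a spanning tree, and such a point is integral. The level can only decrease as $\sigma$ grows. The systems of level $1$ retract onto the poset of simplices of $\mathcal C_f$. By (4), it suffices to show that, for $\ell\ge2$, the poset $\mathcal S^{\le\ell}$ is obtained from $\mathcal S^{<\ell}$ by attaching cells of dimension at least $\epsilon(n-1)$.

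The *core* of a system is the union of the supports of its minimizers. Replacing each system of level $\ell$ by its core is a deformation retraction of $\mathcal S^{\le\ell}$ that fixes $\mathcal S^{<\ell}$. So we need only add the cores.

Let $\sigma$ be a core of level $\ell$. Its minimizers form a polytope $\Pi_\sigma$ in one orthant. Coorient the walls so that this is the positive orthant. Near an interior point of $\Pi_\sigma$, the norm is affine and has a minimum, so it is constant.

It follows that each piece $X_v$ has the same number $r_v\ge1$ of inputs and outputs, and that $\Pi_\sigma$ is the whole nonnegative part of $Z(\sigma)$. If there are $V$ pieces, of genera $g_v$, then
$$\dim\Pi_\sigma=V-1,\qquad\sum_v(g_v+r_v-1)=n-1.$$
The cores of level $\ell$ contained in $\sigma$ correspond to the faces of $\Pi_\sigma$.

A system $\tau\supset\sigma$ has level less than $\ell$ exactly when its restriction to some piece with $r_v\ge2$ lies in $D(X_v)$. Indeed, if $\mathrm{wt}(U)<r_v$, then changing an interior point of $\Pi_\sigma$ by a small multiple of the coboundary of $U$ lowers the norm. If no such $U$ exists, the max-flow min-cut theorem extends the unit circulation on the dual graph of $\sigma$ to a circulation on that of $\tau$ of absolute value at most $1$. Pairing with this circulation bounds the norm below by $\ell$.

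**Step 3: an order on the cores.** Call a piece *thin* if $r_v=1$, and *thick* otherwise. Thin pieces have positive genus. Some piece is thick, since otherwise $f$ would be divisible by $\ell$.

Let $\sigma^\circ\subset\sigma$ consist of the walls adjacent to a thick piece. It is obtained by merging chains of thin pieces. It is again a core of level $\ell$, because weight can be moved along such a chain. Add the cores in increasing lexicographic order of
$$\big(\text{total genus of the thin pieces},\ |\sigma^\circ|,\ -|\sigma|\big).$$

Suppose that $\sigma'\subsetneq\sigma$ are cores. The difference of interior minimizers is a coboundary that is positive on $\sigma\setminus\sigma'$. So these walls form an acyclic directed graph within each piece $X_{v'}$ of $\sigma'$. The unit flow there decomposes into $r_{v'}$ paths. Hence $r_v\le r_{v'}$ for every piece $X_v\subset X_{v'}$.

It follows that the thin genus of $\sigma'$ is at most that of $\sigma$, and that equality implies $(\sigma')^\circ\subset\sigma^\circ$. Consequently, $\sigma'$ precedes $\sigma$ exactly when $\sigma'\not\supset\sigma^\circ$.

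**Step 4: the links.** Suppose $\sigma\ne\sigma^\circ$. When $\sigma$ is added, the lower part of its link consists of the faces of $\Pi_\sigma$ that do not contain the proper face $\Pi_{\sigma^\circ}$. They form a ball, so the link is contractible.

Suppose $\sigma=\sigma^\circ$. The lower part of its link is $\partial\Pi_\sigma$. The upper part consists of the systems of smaller level containing $\sigma$, and of the cores obtained by subdividing its thin pieces.

In each thin piece, discard the walls that do not separate the input from the output. In each thick piece, discard all walls unless they form an element of $D(X_v)$. This is a deformation retraction, and it shows that the link is homotopy equivalent to the join
$$S^{V-2}*\mathop{\ast}_{v\text{ thick}}D(X_v)*\mathop{\ast}_{v\text{ thin}}Y(g_v;1,1).$$
There are at most $V-1$ thin pieces. By Lemmas 4.3 and 4.6, this join has
$$e\ \ge\ V-1+\sum_{\text{thick}}\epsilon(g_v+r_v-1)+\sum_{\text{thin}}\epsilon(g_v-1)\ \ge\ \epsilon(n-1).\qquad∎$$

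## 5. Stabilizers of spheres

Let $X$ be the three-dimensional cobordism of genus $m\ge1$ with one input and one output. Its fundamental groupoid on two boundary base points is freely generated by $F=\langle x_1,\dots,x_m\rangle$ and a path $\eta$ from the input to the output.

Let $\Delta_m\cong F\rtimes\mathrm{IA}_m$ be the group of automorphisms of this groupoid that fix both objects and act trivially on $F^{\mathrm{ab}}$. It acts on the systems in $X$ [Lau]. Define $\delta:\Delta_m\to\mathbb Z^m$ by $\delta(\alpha)=[u]$, where $\alpha(\eta)=u\eta$.

For $m\ge2$, pushing the two boundary spheres gives an extension
$$1\to F\times F\to\Delta_m\to\mathrm{IO}_m\to1,\qquad\delta(u,v)=[u]-[v].\tag{5}$$
The subgroup $\mathrm{IA}_m$ fixing $\eta$ acts diagonally on $F\times F$.

**Lemma 5.1.** Let $\xi$ be a nonzero homomorphism from $\mathbb Z^m$ to an abelian group. Let $V$ be a $\Delta_m$-module on which $z-1$ is invertible whenever $\xi\delta(z)\ne0$. Then $H_i(\Delta_m;V)=0$ for $m\ge2i+2$.

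*Proof.* Let $\mathcal N_\xi\subset\mathcal N(X)$ consist of the systems on whose complement $\xi$ is nonzero. For any other system in $\mathcal N(X)$, the class $\xi$ is uniquely a combination of the classes of its spheres. Such a system therefore contains a unique minimal system $\sigma\notin\mathcal N_\xi$.

So $\mathcal N(X)$ is obtained from $\mathcal N_\xi$ by attaching cones on the complexes $\partial\sigma*\mathrm{Lk}(\sigma)$. These have $e\ge m-1$ by (C1), and hence $e(\mathcal N_\xi)\ge m-1$. The same argument applies to links. Thus $\mathcal N_\xi$ is weakly Cohen–Macaulay of dimension $m-2$.

Label each sphere of a simplex by a loop $\gamma\in F$ that crosses it once, misses the other spheres, and has $\xi(\gamma)\ne0$. Labels exist because $\xi$ is nonzero on the complement. By (C3), the labelled complex is $(i-1)$-connected.

The group $\Delta_m$ acts on this complex without rotations. The stabilizer of a $p$-simplex is $\Delta_{m-p-1}$, and $\xi\delta$ is nonzero on it. By induction on $i$ and the isotropy spectral sequence, $H_i(\Delta_m;V)$ is generated by the images of the homology of the vertex stabilizers.

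The stabilizer of a vertex with label $\gamma$ commutes with the element $z$ that pushes the input around $\gamma$. On the homology of the group generated by the stabilizer and $z$, the operator $z-1$ is both zero and invertible. So this homology vanishes, and the images are zero. ∎

**Proposition 5.2.** Over $\mathbb Z^m$, the group $\Delta_m$ is:

1. $1$-tame for all $m\ge1$;
2. $2$-tame for $m\ge3$;
3. $(k+1)$-tame if $k\ge2$, $m\ge2k+4$, and $\mathrm{IO}_m$ has type $F_k$.

*Proof of (1).* The kernel $[F,F]\rtimes\mathrm{IA}_m$ is generated by $\mathrm{IA}_m$ and the commutators $[x_i,x_j]$. It is therefore finitely generated.

*Proof of (2).* For a finitely generated free group $\Lambda$ mapping to $\mathrm{IA}_m$, put $\Delta(\Lambda)=(F\times F)\rtimes\Lambda$. This group is finitely presented and maps to $\Delta_m$. Write $x_i$ and $y_i$ for the generators of the two copies of $F$. Let $\chi$ be the first coordinate of $\delta$, so that $\chi(x_1)=1$ and $\chi(y_1)=-1$.

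For each $i\ge2$ choose $j(i)\notin\{1,i\}$. Let $\Lambda_0$ be free on generators that act by
$$\lambda_i:x_i\mapsto x_1x_ix_1^{-1},\qquad\mu_i:x_{j(i)}\mapsto x_{j(i)}[x_1,x_i],$$
and fix the other basis elements. We claim that the kernel of $\chi$ on $\Delta(\Lambda_0)$ is finitely presented.

Suppose a homomorphism $\chi$ onto $\mathbb Z$ has finitely presented kernel $K$, and $\chi(s)=\pm1$. Two operations keep the kernel finitely presented. Adjoining a generator, subject only to commuting with $s$, replaces $K$ by $K*\mathbb Z$. Killing an element of $K$ that commutes with $s$ adds one relation to $K$. We build $\Delta(\Lambda_0)$ from $\langle x_1\rangle$ by these operations.

* Adjoin all the $y_j$, $\lambda_i$ and $\mu_i$, commuting with $x_1$. Then adjoin $x_2,\dots,x_m$, commuting with $y_1$.
* Impose the relators giving the action of $\Lambda_0$ on the $y_j$. They commute with $x_1$. Now $y_1$ commutes with $\Lambda_0$.
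* Impose the relators giving the action on the $x_j$. They commute with $y_1$.
* Kill $[x_i,y_j]$ for distinct $i,j\ge2$. This element commutes with $x_1^{-1}\lambda_i$.
* Conjugating $[x_i,y_{j(i)}]=1$ by $\mu_i$ shows that $x_i$ commutes with $c=[y_1,y_i]$. Therefore
$$y_1[x_i,y_i]y_1^{-1}=[x_i,cy_i]=c[x_i,y_i]c^{-1}.$$
So $[x_i,y_i]$ commutes with $c^{-1}y_1$, and we may kill it.

This proves the claim.

We now use the Bieri–Neumann–Strebel–Renz invariants, with a symmetry argument as in [CEP]. For a finitely presented group, $\Sigma^2$ is open in the character sphere. The kernel of a map onto a free abelian group is finitely presented exactly when all nonzero characters factoring through that map lie in $\Sigma^2$ [R].

Thus $\Sigma^2(\Delta(\Lambda_0))$ contains a neighbourhood $U$ of $\chi$ in the character sphere of $\mathbb Z^m$. Every $\mathrm{GL}_m(\mathbb Z)$-orbit meets $U$: add a large multiple of another nonzero coordinate to the first coordinate. So finitely many translates of $U$ cover the sphere. Each translate lies in $\Sigma^2(\Delta(\Lambda'))$, where $\Lambda'$ is obtained by conjugating the action of $\Lambda_0$ in $\mathrm{Aut}(F)$.

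Choose $\Lambda$ mapping onto $\mathrm{IA}_m$ and containing all these groups $\Lambda'$ as free factors. Then $\Delta(\Lambda)$ is a multiple HNN extension of each $\Delta(\Lambda')$, with edge groups $F\times F$. Every nonzero character of $\mathbb Z^m$ is nonzero on both copies of $F$, so it lies in $\Sigma^1(F\times F)$.

For a finite graph of groups, a character lying in $\Sigma^2$ of the vertex groups and in $\Sigma^1$ of the edge groups lies in $\Sigma^2$ of the whole group [Me]. Hence the kernel $K$ of $\delta$ on $\Delta(\Lambda)$ is finitely presented.

The kernel $R\subset K$ of the surjection $\Delta(\Lambda)\to\Delta_m$ meets the normal subgroup $F\times F$ trivially, and so commutes with it. Also $\Delta(\Lambda)=K\cdot(F\times F)$. Therefore a finite subset of $R$ has the same normal closure in $K$ as in $\Delta(\Lambda)$.

So $\Delta_m$ is a direct limit of quotients of $\Delta(\Lambda)$ in which $\ker\delta$ is finitely presented. Every map from a finite complex to $B\Delta_m$ factors through the classifying space of one of these quotients. This proves (2).

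*Proof of (3).* By (5), $\Delta_m$ is finitely presented. So the direct system above stabilizes, and $\ker\delta$ is finitely presented.

Choose $B\mathrm{IO}_m$ with finite $k$-skeleton, and let $J$ be a finite subcomplex containing that skeleton. Let $Z$ be the restriction to $J$ of the fibration given by (5). It is homotopy equivalent to a finite complex, and $\pi_1Z=\Delta_m$. Every map from a finite complex to $B\Delta_m$ factors through such a $Z$. We show that $\hat Z$ has type $F_{k+1}$.

Let $\xi:\mathbb Z^m\to\mathbb R$ be nonzero, and let $V$ be the Novikov completion of $\mathbb Z\Delta_m$ with respect to $\xi\delta$. Then $z-1$ is a unit whenever $\xi\delta(z)\ne0$, and each factor of $F\times F$ contains such a $z$. Hence $H_q(F\times F;V)=0$ for $q\le1$.

The pair $(B\mathrm{IO}_m,J)$ has cells only in dimensions at least $k+1$. The relative Serre spectral sequence therefore gives $H_i(B\Delta_m,Z;V)=0$ for $i\le k+2$. By Lemma 5.1,
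$$H_i(Z;V)=0\qquad(i\le k+1).$$

We now apply the Bieri–Renz–Sikorav criterion for chain complexes [FGS]. It says that a finite free $\mathbb Z\Delta_m$-complex whose Novikov homology vanishes through degree $k+1$, for every nonzero character factoring through $\delta$, is chain equivalent over $\mathbb Z[\ker\delta]$ to a free complex that is finitely generated through degree $k+1$. Since $\pi_1\hat Z=\ker\delta$ is finitely presented, Wall's theorem [W] shows that $\hat Z$ has type $F_{k+1}$. ∎

## 6. Proofs of the main theorems

Mapping class groups and $\mathrm{Out}(F_n)$ are of type $F_\infty$, as Section 2 requires.

### Proof of Theorem A

Let $G$ be the mapping class group, and let $t$ be the transvection along a primitive class $x$. Let $f$ be the Poincaré dual of $x$. The group $G_{\langle t\rangle}$ acts on $\mathcal C_f$, which is $(g-3)$-connected by Theorem 4.1.

The action has no rotations. Indeed, the group fixes $x$ and acts trivially on $x^\perp/x$, and each piece of a simplex contributes a nonzero direct summand to $x^\perp/x$.

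The Dehn twist about a curve of a simplex is central in the stabilizer of that simplex, and it maps to a generator of $\langle t\rangle$. By (T3) and Lemma 3.1, $G_{\langle t\rangle}$ is $(g-2)$-tame. Starting from Johnson's finite generation theorem, apply Theorem 3.2 for $k=1,\dots,g-3$. This shows that $\mathcal I_g$ has type $F_{g-2}$.

The groups with a puncture or a boundary component are extensions of $\mathcal I_g$ by the fundamental group of the surface or of its unit tangent bundle. Both of these have type $F_\infty$. ∎

### Proof of Theorem B

It suffices to treat $\mathrm{IO}_n$, since $\mathrm{IA}_n$ is an extension of it by a free group of rank $n$. Let $G\le\mathrm{Out}(F_n)$ be the preimage of $\mathrm{SL}_n(\mathbb Z)$. Each transvection $t$ lies in a group
$$A=\{v\mapsto v+f(v)w\ :\ w\in\ker f\}\cong\mathbb Z^{n-1}$$
with $f$ primitive. The group $G_A$ acts on the complex of spheres $\mathcal C_f$.

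The dual graph of a $p$-simplex is a cycle. Its pieces have positive genera $m_0,\dots,m_p$, and their first homology groups decompose $\ker f$ as a direct sum. Since $G_A$ fixes $f$ and acts trivially on $\ker f$, there are no rotations.

The subgroup of $\mathrm{Out}(F_n)$ fixing each cooriented sphere of the simplex is the product of the automorphism groups of the fundamental groupoids of the pieces [Le]. Hence the stabilizer in $G_A$, with its map to $A$, is
$$\Delta_{m_0}\times\dots\times\Delta_{m_p}\longrightarrow\mathbb Z^{m_0}\oplus\dots\oplus\mathbb Z^{m_p}=A.\tag{6}$$

Let $n\ge4$. By Proposition 5.2, (T1) and (T2), the vertex stabilizers in $G_{\langle t\rangle}$ are $2$-tame and all simplex stabilizers are $1$-tame. The complex $\mathcal C_f$ is simply connected. Lemma 3.1 and Theorem 3.2, together with Magnus's theorem, show that **$\mathrm{IO}_n$ is finitely presented**.

For higher finiteness we must avoid pieces of small genus.

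**Lemma 6.1.** Let $R\ge3$, $l\ge1$ and $n-1\ge lR$. There is a subcomplex $\mathcal C'\subset\mathcal C_f$ with $e(\mathcal C')\ge l$ in which every piece of every simplex has genus at least $R$. It is invariant under a finite-index subgroup $G_A^0\le G_A$ that contains all simplex stabilizers.

*Proof.* First let $J\subset\{1,\dots,m-1\}$ have gaps at least $3$. Let $Y^J\subset Y=Y(m;1,1)$ consist of the walls whose inside genus lies in $J$. We claim that $e(Y^J)\ge|J|$.

Add the missing walls in increasing order of genus. The link of a wall of genus $i$ is $Y(i;1,1)*Y(m-i;1,1)^{J'}$, where $J'=\{j-i:j\in J,\ j>i\}$. By Lemma 4.3 and induction on $m$, this link has
$$e\ge\lceil(i-1)/3\rceil+|J'|\ge|J|.$$
Also $e(Y)\ge\lceil(m-1)/3\rceil\ge|J|$. The claim follows from (4).

Assign to an oriented edge of $\mathcal C_f$ the genus of the piece running from its first sphere to its second. This is a cocycle modulo $n-1$. Since $\mathcal C_f$ is simply connected, it is the coboundary of a colouring of the vertices by $\mathbb Z/(n-1)$. The group $G_A$ acts on the colours by translations. Let $G_A^0$ be the kernel of this action, and let $\mathcal C'$ be spanned by the vertices of colours $0,R,\dots,(l-1)R$.

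Consider a simplex with none of these colours. Its link in $\mathcal C'$ is a join of posets $Y^J$ with $\sum|J|=l$, so it has $e\ge l$. Adding such simplices in order of dimension builds $\mathcal C_f$ from $\mathcal C'$ by cells of dimension at least $l$. Since $e(\mathcal C_f)\ge l$, the lemma follows from (4). ∎

Put $n_k=2(k+1)!-1$. We prove by induction on $k\ge2$ that $\mathrm{IO}_n$ has type $F_k$ for $n\ge n_k$. The case $k=2$ was proved above.

Let $n\ge n_{k+1}$, and apply Lemma 6.1 with $l=k+2$ and $R=n_k\ge2k+4$. The complex $\mathcal C'$ is $k$-connected. By Proposition 5.2(3) and (T1), all its stabilizers (6) are $(k+1)$-tame. By (T2) and Lemma 3.1, $G_A^0\cap G_{\langle t\rangle}$ is $(k+1)$-tame over $\langle t\rangle$. Theorem 3.2 completes the induction. ∎

### Proof of Theorem C

Fix $k\ge1$ and let $n$ be large. By Theorem B, $H_q(\mathrm{IO}_n;\mathbb C)$ is finite-dimensional for $q\le k$. We show that $A$ acts on it unipotently.

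Let $\xi:A\to\mathbb C^\times$ be nontrivial, and apply Lemma 6.1 with $l=k+1$ and $R=2k+2$. By Lemma 5.1 and the Künneth formula, each stabilizer (6) has zero homology with coefficients in $\mathbb C_\xi$ through degree $k$. Since $\mathcal C'$ is $(k-1)$-connected, the same holds for $G_A^0$. By transfer, it holds for $G_A$.

Suppose that $\xi^{-1}$ is an eigencharacter of $A$ on some $H_q(\mathrm{IO}_n;\mathbb C)$ with $q\le k$, and take $q$ minimal. In the spectral sequence
$$H_i\big(A;H_j(\mathrm{IO}_n;\mathbb C)\otimes\mathbb C_\xi\big)\Longrightarrow H_{i+j}(G_A;\mathbb C_\xi),$$
all rows with $j<q$ vanish, and the term in position $(0,q)$ is nonzero. That term survives, which is a contradiction.

So transvections act unipotently on $H_q(\mathrm{IO}_n;\mathbb Q)$ for $q\le k$. The spectral sequence of $\mathrm{IA}_n\to\mathrm{IO}_n$ gives the same conclusion for $\mathrm{IA}_n$.

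By [BMS], a finite-dimensional representation of $\mathrm{SL}_n(\mathbb Z)$ over $\mathbb Q$, with $n\ge3$, agrees with an algebraic representation on a finite-index subgroup. Unipotent matrices have unique unipotent roots. So in our case the two representations agree on every elementary matrix, and hence everywhere. Inducing to $\mathrm{GL}_n(\mathbb Z)$ exhibits $H^k(\mathrm{IA}_n;\mathbb Q)$ as a summand of $V\oplus(V\otimes\det)$ with $V$ algebraic. It is therefore algebraic.

Lindell [Li, Theorem A and Appendix] proved that, if the cohomology of $\mathrm{IA}_n$ is stably finite-dimensional, then its algebraic part is stably $H_A^*(\mathrm{IA}_n;\mathbb Q)\otimes\mathbb Q[y_4,y_8,\dots]$, with $H_A^*\cong W_*^\vee$. Theorem B verifies the hypothesis, and we have just shown that the algebraic part is the whole cohomology. ∎
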